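# Canonical decompositions of graphs of bounded tree-width: isomorphism in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every fixed $w$, graphs of tree-width at most $w$ can be labelled canonically, and hence tested for isomorphism, in deterministic linear time. The proof rests on a canonical star-decomposition. Its central part is an arbitrarily small fraction of the graph, its adhesion does not depend on that fraction, and each of its other parts has a bounded number of orbits.

## Introduction

A tree-decomposition is *canonical* if the rule that produces it commutes with graph isomorphisms. Carmesin, Diestel, Hamann and Hundertmark [9] constructed such decompositions that tell apart the $k$-blocks and tangles of a finite graph. In a sequel [10] they studied how small the parts can be made. They observed that canonical decompositions cannot witness tree-width: a long cycle has no invariant set of separations along which it could be cut.

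This observation accounts for the special position of the isomorphism problem on graphs of bounded tree-width. Most problems on these graphs are solved in linear time by finding a decomposition [6] and working along it [12]. To compare two graphs, however, one needs decompositions that correspond to each other. The known algorithms therefore work with a large family of decompositions, and their running time reflects this.

For trees, isomorphism can be tested in linear time [1], and for tree-width at most $3$ in time $O(n\log n)$ [3]. For tree-width $w$, Bodlaender [5] obtained time $O(n^{w+4.5})$. Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [18] removed $w$ from the exponent, with time $2^{O(w^5\log w)}n^5$. The dependence on $w$ was improved in [15], and Elberfeld and Schweitzer [14] showed that logarithmic space suffices. We know of no near-linear time bound for any $w\ge4$.

We show that the optimal dependence on $n$ is attained for every $w$. A *canonical labelling* numbers the vertices of each input graph so that isomorphic inputs become identical.

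**Theorem A.** *For every $w$ there is a deterministic algorithm that computes a canonical labelling of any vertex-coloured $n$-vertex graph of tree-width at most $w$ in time $O(n)$.*

Thus isomorphism is decidable in linear time on every minor-closed class that omits a planar graph. By passing to incidence graphs, the same holds for relational structures of fixed signature and bounded tree-width.

The theorem comes from a new answer to the question of how small canonical parts can be. Call a connected coloured graph *$b$-tame* if its automorphism group has at most $b$ orbits and, for every vertex $x$ and every $i$, at most $b$ vertices lie at distance exactly $i$ from $x$. Graphs of order at most $b$ are $b$-tame, and so are uncoloured cycles when $b\ge2$. A component $C$ of $G-Z$ is called *$b$-tame* if it becomes a $b$-tame graph when each of its vertices is given its set of neighbours in $Z$ as an additional colour.

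**Theorem B.** *For every $w$ there is an $\ell$ with the following property. For every $\varepsilon>0$ there are a number $b$ and a linear-time algorithm that finds, in any coloured $n$-vertex graph $G$ of tree-width at most $w$, a canonical vertex set $Z$ such that*

1. *$|Z|\le\varepsilon n$;*
2. *every component of $G-Z$ has at most $\ell$ neighbours, and these components have at most $\varepsilon n+1$ distinct neighbourhoods;*
3. *every component of $G-Z$ is $b$-tame.*

The set $Z$ and the sets $C\cup N(C)$, for the components $C$ of $G-Z$, are the parts of a canonical star-decomposition of adhesion at most $\ell$. It is essential that $\ell$ does not depend on $\varepsilon$. This allows us to replace the outer parts by small gadgets, halve the graph, and repeat.

Repeated canonical reduction, with highly regular graphs as the exceptional case, is the plan of Hopcroft and Wong [17] for planar graphs. Replacing parts with few neighbours by equivalent gadgets goes back to [2]; see also [7], and [19] for a use in canonisation. Bourneuf, Carmesin, Kurkofka and Planken [8] have recently extended Tutte's decomposition, with its cyclic parts, to separations of all orders up to bounded errors. We shall not need their theorem, since the cyclic parts we meet are locally homogeneous and can be treated directly.

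Section 1 shows how to enlarge any vertex set canonically so that the remaining components have few neighbours. In Section 2 we prove that a graph of bounded degree and tree-width with few local isomorphism types is tame. These results are combined in Section 3 to prove Theorem B, and Section 4 derives Theorem A.

For the rest of the paper we fix $w$ and put $k:=2w+2$. Graphs are simple, and finite unless stated otherwise. They are vertex-coloured, and isomorphisms preserve colours. Algorithms run on a word RAM, and the colours of an $n$-vertex input are integers in $\{1,\dots,n\}$.

## 1. Bounding the adhesion

Throughout this section $G$ has tree-width at most $w$. We begin with a standard lemma, whose conclusion is not canonical.

**Lemma 1.1.** *For every $X\subseteq V(G)$ there is a set $Y\supseteq X$ with $|Y|\le k|X|$ such that every component of $G-Y$ has at most $k$ neighbours. The components of $G-Y$ have at most $2^{k+1}|X|+1$ distinct neighbourhoods.*

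*Proof.* Take a rooted tree-decomposition of width at most $w$. For each $x\in X$ mark a node whose part contains $x$, and close the set of marked nodes under taking least common ancestors. At most $2|X|$ nodes are now marked. Let $Y$ be the union of their parts.

Each component of the tree minus the marked nodes is adjacent to at most two marked nodes. If there are two, one is the nearest marked proper ancestor of the other. So every non-empty neighbourhood of a component of $G-Y$ lies in one of at most $2|X|$ sets of size at most $k$. ∎

To make this canonical we overlay all the maximal candidates for such components. This idea is taken from Cygan et al. [13], as is the following term. Given $X$, a *chip* is an inclusion-maximal connected set $C\subseteq V(G)\setminus X$ with $|N(C)|\le k$. Let $X^*$ consist of the vertices that lie in no chip, together with the neighbours of all chips. Then $X\subseteq X^*$, and $X^*$ is determined by $G$ and $X$ without any choices.

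**Lemma 1.2.** *There are constants $c_0$ and $\ell$, depending only on $w$, such that the following holds for all $X\subseteq V(G)$.*

1. *$|X^*|\le c_0|X|$.*
2. *Every component of $G-X^*$ lies in a chip and has at most $\ell$ neighbours.*
3. *The components of $G-X^*$ have at most $c_0|X|+1$ distinct neighbourhoods.*

*Proof.* We first show that

$$\text{no vertex lies in more than }4^k\text{ chips.}\tag{1}$$

Add a new vertex $t$ adjacent to the vertices of $X$. If $C$ is a chip containing $v$, then $N(C)$ separates $v$ from $t$, and $C$ is the component containing $v$ after its deletion. By the maximality of $C$, no $v$–$t$ separator of size at most $k$ leaves $v$ in a strictly larger component. Thus $N(C)$ is an *important* $v$–$t$ separator. There are at most $4^k$ important separators of size at most $k$ between two given vertices [11], which proves (1).

Let $Y$ be given by Lemma 1.1. Every component of $G-Y$ lies in a chip. A chip that avoids $Y$ is, by maximality, a component of $G-Y$, so its neighbours lie in $Y$. Hence $X^*$ is contained in the union of $Y$ and the neighbourhoods of the chips meeting $Y$. By (1) we have $|X^*|\le(1+k4^k)|Y|$, which gives the first assertion.

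Now let $K$ be a component of $G-X^*$. Some chip $C$ meets $K$, and $K\subseteq C$ because $K$ avoids $N(C)$. A neighbour $x$ of $K$ outside $N(C)$ lies in $C\cap X^*$, so $x\in N(C')$ for a chip $C'\ne C$. This $C'$ meets $C\cup N(C)$. If it avoided $N(C)$ it would be a proper subset of $C$, contrary to its maximality. So $C'$ meets $N(C)$, and by (1) there are at most $k4^k$ such chips. Therefore $K$ has at most $\ell:=k+k^24^k$ neighbours.

Finally, apply Lemma 1.1 to $X^*$ to obtain a set $Y'$. At most $k|X^*|$ components of $G-X^*$ meet $Y'$. The others are components of $G-Y'$, and have at most $2^{k+1}|X^*|+1$ distinct neighbourhoods. This gives the last assertion for a suitable $c_0$. ∎

## 2. Bounding the number of orbits

Let $H$ be a set of vertices of a graph $G$, and let $K$ be a component of $G-H$. Write $B_j(v)$ for the subgraph of $K$ induced by the vertices at distance at most $j$ from $v$ in $K$, rooted at $v$. Add to it its neighbours in $H$ and the edges joining them to $B_j(v)$, giving all the added vertices one special colour. The isomorphism type of the resulting rooted graph is the *$j$-view* of $v$. If no set $H$ is mentioned, it is empty.

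When there are few views, each of them occurs near every vertex.

**Lemma 2.1.** *Suppose that the vertices of $K$ have at most $r$ distinct $\rho$-views, where $\rho\ge r$. Then for all $u,v\in K$ there is a vertex at distance less than $r$ from $u$ that has the same $(\rho-r)$-view as $v$.*

*Proof.* Call two $\rho$-views adjacent if they belong to adjacent vertices of $K$. The resulting graph of views is connected, so it contains a path of length less than $r$ from the view of $u$ to that of $v$.

If two vertices have the same $j$-view, then every neighbour of one in $K$ has the same $(j-1)$-view as some neighbour of the other. Starting at $u$, we can therefore follow the path of views in $K$, losing one unit of radius at each step. ∎

The next theorem identifies the graphs in which local information fails to single out a small set of vertices. The use of a limit graph follows Babai [4]. The covering map is of the kind studied in local-to-global rigidity [21].

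**Theorem 2.2.** *For all $d$ and $r$ there are $\rho$ and $b$ such that the following holds. If $K$ is a connected graph of maximum degree at most $d$ and tree-width at most $w$ whose vertices have at most $r$ distinct $\rho$-views, then $K$ is $b$-tame.*

*Proof.* Suppose not. Then for every $n$ there is such a graph $K_n$, with at most $r$ distinct $n$-views, that is not $n$-tame. In particular $|K_n|>n$. We may assume that all colours lie in $\{1,\dots,r\}$.

Pick $x_n\in K_n$. After passing to a subsequence, there is an infinite connected graph $L$ with a vertex $o$ such that, for every $j$, we have $B_j(x_n)\cong B_j(o)$ for all large $n$. By Lemma 2.1,

$$\text{for every }j\text{ and all large }n,\text{ every }j\text{-view in }K_n\text{ occurs in }L.\tag{2}$$

For each $j$ there are at most $r$ distinct $j$-views in $L$. By König's lemma, two vertices of $L$ with equal $j$-views for all $j$ lie in the same orbit. So $L$ has at most $r$ orbits.

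We shall find a number $b$, depending only on $L$, such that $K_n$ is $b$-tame for all large $n$. This will be a contradiction.

**The graph $L$ has two ends.** Fix $R$. For every $s$, one can delete at most $(w+1)|K_n|/s$ vertices from $K_n$ so that all remaining components have order at most $s$. (Repeatedly delete a lowest part of a rooted tree-decomposition below which, counting that part itself, more than $s$ vertices remain.) Enlarge the deleted set to a set $Y$ by Lemma 1.1.

If $s$ is large in terms of $R,r,d,w$, some vertex $z$ has distance greater than $R+r$ from $Y$. Then $B_{R+r}(z)$ lies in a connected set of at most $s$ vertices with at most $k$ neighbours. This is a property of the $(s+1)$-view of $z$. So for large $n$, Lemma 2.1 provides a vertex with the same property within distance $r$ of $x_n$.

It follows that, in $L$, the ball $B_R(o)$ lies in a finite set with at most $k$ neighbours. As $R$ was arbitrary, $L$ does not contain $k+1$ disjoint rays.

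An infinite, connected, locally finite graph with finitely many orbits has one, two or infinitely many ends. If it has only one, it contains infinitely many disjoint rays [16, 22].[^1] Hence $L$ has exactly two ends.

[^1]: These facts are often stated for vertex-transitive graphs. For the general case, pass to the graph on a single orbit in which vertices at distance at most a suitable constant are adjacent. This graph has the same ends, and the existence of infinitely many disjoint rays carries over since the degrees are bounded.

**A coordinate on $L$.** Let $S$ be a finite connected set separating the two ends. Taking a limit of geodesics through $S$ gives a geodesic double ray $\dots v_{-1}v_0v_1\dots$ joining them. It meets every image of $S$ under an automorphism, so every vertex of $L$ is within bounded distance of it.

Let $p(u)$ be the index of a vertex of this double ray nearest to $u$. There is a constant $c$ such that $\operatorname{dist}(u,v_{p(u)})\le c$ for all $u$, the values of $p$ at adjacent vertices differ by at most $c$, and

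$$\bigl|\operatorname{dist}(u,v)-|p(u)-p(v)|\bigr|\le c\qquad\text{for all }u,v.\tag{3}$$

The sets $p^{-1}(j)$ are non-empty and have bounded size. Write $L[i,j]$ for the subgraph induced by the vertices $u$ with $i\le p(u)\le j$.

Put $t:=12c$. If $\alpha$ is a distance-preserving map from a subset of $L$ containing $u$ into $L$, then there is a sign $\eta\in\{1,-1\}$ such that

$$\bigl|p(\alpha v)-p(\alpha u)-\eta\,(p(v)-p(u))\bigr|\le t\tag{4}$$

for all $v$ in its domain. Indeed, by (3) the numbers $p(v)-p(u)$ and $p(\alpha v)-p(\alpha u)$ agree in absolute value up to $2c$. Applying (3) to pairs of vertices shows that their relative sign is the same for all $v$ with $|p(v)-p(u)|>5c$. For the other $v$ either sign will do.

**A covering map.** Put $A:=20t$ and $A':=A+3c$. By König's lemma and the finiteness of the number of orbits, there is a $\sigma\ge A'$ with the following property: every isomorphism between two rooted balls of radius $\sigma$ in $L$ agrees on the concentric ball of radius $A'$ with an automorphism of $L$.

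Let $K=K_n$, with $n$ so large that (2) holds for $j=\sigma+1+c$. Fix one representative for each orbit of $L$. Given $x\in K$, choose a representative $x_0$ with the same $(\sigma+1+c)$-view as $x$, and shift the indices so that $p(x_0)=0$. We claim that there is a map $\varphi\colon L\to K$ such that

$$\varphi(x_0)=x,\ \text{ and }\varphi\text{ maps every ball }B_A(v)\text{ isomorphically onto }B_A(\varphi v).\tag{5}$$

We construct isomorphisms $\psi_j$ from $B_{\sigma+1}(v_j)$ onto balls of $K$, starting with one, $\psi_0$, that sends $x_0$ to $x$. Suppose $\psi_j$ has been defined for some $j\ge0$. By (2) there is an isomorphism $\chi$ from a ball of $L$ onto $B_{\sigma+1}(\psi_jv_{j+1})$. Then $\chi^{-1}\psi_j$ maps $B_\sigma(v_{j+1})$ isomorphically onto a ball of $L$, so it agrees on $B_{A'}(v_{j+1})$ with an automorphism $\gamma$. Let $\psi_{j+1}$ be the restriction of $\chi\gamma$ to $B_{\sigma+1}(v_{j+1})$. It agrees with $\psi_j$ on $B_{A'}(v_{j+1})$. Proceed in the same way for negative indices.

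Now put $\varphi(u):=\psi_{p(u)}(u)$. A vertex $u\in B_{A+c}(v_j)$ is within distance $A'$ of $v_h$ for every $h$ between $j$ and $p(u)$. Hence $\varphi$ agrees with $\psi_j$ on $B_{A+c}(v_j)$, and (5) follows.

By (5), paths in $K$ lift to $L$. A geodesic starting at $x$ lifts to a geodesic starting at $x_0$. So the vertices at distance $i$ from $x$ are images of vertices at distance $i$ from $x_0$, and by (3) their number is bounded in terms of $L$. This is one half of tameness.

**Counting the orbits.** Let $m\ge0$ be least such that $\varphi$ is not injective on $L[0,m]$. Choose distinct $u,u'\in L[0,m]$ with $\varphi(u)=\varphi(u')$ and $p(u')=m$, and put $i:=p(u)$. By (5) and (3), we have $m-i\ge A-c\ge19t$.

Again by (5), there is an isomorphism $\alpha\colon B_A(u)\to B_A(u')$ with $\varphi\alpha=\varphi$. It preserves distances in $L$ on $B_{A/2}(u)$, so it satisfies (4) there.

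If $\eta=-1$, then $v_{i+2t}$ and its image under $\alpha$ are distinct vertices of $L[0,m-1]$ with the same image under $\varphi$. This contradicts the choice of $m$, so $\eta=1$. The same argument, applied to $v_{i-2t}$, shows that $i<2t$.

Put $M:=L[0,m+5t]$ and $M^\circ:=L[c,m+5t-c]$. By (4), the map $\alpha$ sends $L[0,c]$ into $M^\circ$, and $\alpha^{-1}$ sends $L[m+5t-c,\,m+5t]$ into $M^\circ$. Hence $M$ and $M^\circ$ have the same set of image vertices under $\varphi$. As all neighbours of $M^\circ$ lie in $M$, this set is closed under taking neighbours in $K$. It is therefore all of $V(K)$.

Thus $\varphi$ is injective on $L[0,m-1]$, and the image of this subgraph misses only a bounded number of vertices of $K$. Given $|K|$ and $x_0$, this leaves a bounded number of possibilities for $m$. Moreover, the rooted graph $(K,x)$ arises from $(L[0,m-1],x_0)$ by adding a bounded number of vertices and some edges. By (5), every added edge has both ends among the new vertices and those of $L[0,c]\cup L[m-1-c,\,m-1]$. There are only a bounded number of ways to do this.

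So as $x$ ranges over $K$, the rooted graphs $(K,x)$ fall into a bounded number of isomorphism classes. These classes correspond to the orbits of $K$. All our bounds depend only on $L$, which gives the desired contradiction. ∎

**Example 1.** A long prism and a Möbius ladder of the same order have the same views at any fixed radius. So the graphs in Theorem 2.2 are not determined by their views and their order.

**Example 2.** The bound on the tree-width cannot be omitted. In an asymmetric cubic graph of girth greater than $2\rho+1$, all vertices have the same $\rho$-view, but each forms an orbit of its own.

We need one more consequence of having few views. It concerns the neighbours of $K$ in $H$.

**Lemma 2.3.** *Let $K$ be a component of $G-H$ whose vertices have at most $r$ distinct $\rho$-views, where $\rho\ge r+2r(k+1)$. If some ball $B_\rho(v)$ has at most $k$ neighbours in $H$, then $|N(K)|\le k$.*

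*Proof.* Write $H_i(u)$ for the set of neighbours of $B_i(u)$ in $H$. There is an $i\le2rk$ with $H_i(v)=H_{i+2r}(v)$. Let $U$ be the set of vertices of $K$ with the same $(\rho-r)$-view as $v$. Then $H_i(u)=H_{i+2r}(u)$ for all $u\in U$.

By Lemma 2.1, every vertex of $K$ is at distance less than $r$ from $U$. Any two vertices of $U$ are therefore joined by a sequence in $U$ whose consecutive terms $u,u'$ have distance less than $2r$. For such terms,

$$H_i(u)\subseteq H_{i+2r}(u')=H_i(u').$$

Hence $H_i(u)=H_i(v)$ for all $u\in U$. Every neighbour of $K$ lies in $H_r(u)\subseteq H_{i+2r}(u)$ for some $u\in U$, and so in $H_i(v)$. ∎

## 3. Bounding the size of the central part

We now choose a small canonical set $X$ for which Lemma 1.2 leaves only tame components. Components of unbounded order cannot be avoided: if $G$ is an uncoloured cycle, its only invariant vertex sets are $\emptyset$ and $V(G)$.

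*Proof of Theorem B.* Take $c_0$ and $\ell$ from Lemma 1.2, and choose an integer $r\ge\max\{2,\,c_0k/\varepsilon\}$. Apply Theorem 2.2 with degree bound $r$ and with $r\cdot k!$ views to obtain $\rho_0$ and $b_0$. Put $\rho:=\max\{\rho_0,\ r+2r(k+1)\}$.

Let $H$ be the set of vertices of degree greater than $r$ in $G$. Since $G$ has at most $wn$ edges, $|H|\le2wn/r$. We take views with respect to $H$. The $\rho$-views are graphs of bounded order, and we order them by their lexicographically least encodings.

Call a component $K$ of $G-H$ *uniform* if its vertices have at most $r$ distinct $\rho$-views. Call it a *ring* if, in addition, $|N(K)|\le k$.

In each component $K$ that is not uniform we choose a set $X_K$ as follows. Take the view that occurs least often in $K$, the first such view if there is a tie. Let $X_K^0$ be the set of vertices of $K$ with this view, so that $|X_K^0|\le|K|/r$. Divide the vertices of $K$ into $r$ classes according to their distance in $K$ from $X_K^0$, modulo $r$. Obtain $X_K$ by adding to $X_K^0$ a smallest class, again the first if there is a tie. Then $|X_K|\le2|K|/r$, and every vertex of $K$ is within distance $r$ of $X_K$ in $K$.

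Let $X$ be the union of $H$ and all the sets $X_K$, and put $Z:=X^*$. Every step of this construction commutes with isomorphisms. Since $|X|\le kn/r$, Lemma 1.2 gives assertions 1 and 2.

To prove assertion 3, consider a chip $C$. It lies in a component $K$ of $G-H$.

Suppose first that $K$ is a ring. Then $K$ avoids $X$, so $C=K$. No chip has a neighbour in $K$, and hence $K$ is a component of $G-Z$. Number the neighbours of $K$, and give each vertex of $K$ the set of numbers of its neighbours in $H$ as an additional colour. The $\rho_0$-view of a vertex in this recoloured graph is determined by its old $\rho$-view and the numbers assigned to the vertices of $H$ in that view. So there are at most $r\cdot k!$ such views, and $K$ is $b_0$-tame by Theorem 2.2.

Suppose now that $K$ is not a ring. If $K$ is not uniform, every ball $B_\rho(v)$ in $K$ meets $X$. If $K$ is uniform, every such ball has more than $k$ neighbours in $H$, by Lemma 2.3. In both cases $C$ contains no such ball. So every vertex of $C$ is within distance $\rho$ in $K$ of one of the at most $k$ vertices of $N(C)\cap V(K)$. This gives

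$$|C|\le kr^{\rho+1}.\tag{6}$$

Every component of $G-Z$ lies in a chip. Assertion 3 therefore holds with $b:=\max\{b_0,\ kr^{\rho+1}\}$.

It remains to check the running time. Vertices outside $H$ have bounded degree, so each view can be found and encoded in constant time. A radix sort groups the vertices by component and view, and breadth-first search then yields the sets $X_K$. The chips other than rings satisfy (6). We find them by listing the connected sets of at most that order in $G-H$, and each vertex lies in only a bounded number of these sets. Thus $Z$ is found in time $O(n)$. ∎

## 4. Canonical labelling

We first deal with the outer parts of the decomposition.

**Lemma 4.1.** *For every $b$, a connected $b$-tame graph $K$ can be labelled canonically in time $O(|K|)$. The labelled graph has an encoding of length $O(|K|)$.*

*Proof.* Fix $x\in K$, and consider the labellings that list the vertices in order of their distance from $x$. Encode such a labelling by a sequence of blocks. The $i$th block records the size of the $i$th distance layer, its colours, its inner edges and its edges to the preceding layer. Blocks have bounded length, and each depends only on the orderings of two consecutive layers.

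The lexicographically least sequence can be found layer by layer. At each stage we keep those orderings of the current layer, at most $b!$ of them, that end a least initial segment. For each we keep a pointer to a suitable ordering of the preceding layer. This takes time $O(|K|)$, and the resulting sequence depends only on the isomorphism type of $(K,x)$.

The least of these sequences over all $x\in K$ is thus a canonical encoding of $K$. To find it, we need only try one vertex $x$ from each orbit. As $K$ is connected and has at most $b$ orbits, the ball of radius $b$ around any one vertex meets all of them. This ball has at most $b(b+1)$ vertices, and we try them all. ∎

Next we describe the gadgets. A *piece* is a non-empty coloured graph $P$ together with $j\le\ell$ further vertices, its *terminals*. The terminals are uncoloured, pairwise non-adjacent and numbered $1,\dots,j$, and every component of $P$ has an edge to every terminal. Isomorphisms of pieces respect the numbering. The *group* of a piece consists of the permutations of its terminals that extend to colour-preserving automorphisms of its graph.

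Tree-width at most $w$ is characterised by finitely many excluded minors [20]. It is therefore expressed by a sentence of monadic second-order logic, of quantifier rank $q$ say. The *type* of a piece is the set of sentences of rank at most $q$ that it satisfies, with colours ignored and terminals as constants. We use three standard facts.

* There are only finitely many types.
* If a piece is attached to a graph at its terminals and is then exchanged for a piece of the same type, the rank-$q$ sentences true in the whole graph do not change. In particular, tree-width at most $w$ is preserved.
* The type of a piece of tree-width at most $w$ can be computed in linear time [6, 12].

For every pair of a type and a group that is realised by some piece, fix one piece that realises it, its *representative*. There are finitely many representatives. Let $s$ bound their orders, and take their colours from $\{1,\dots,s\}$. Note that $s$ depends only on $w$, because $\ell$ does.

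*Proof of Theorem A.* Let $G$ have $n$ vertices. If $n<4s$, we try all labellings. Otherwise we apply Theorem B with $\varepsilon:=1/(4s+4)$ to obtain $Z$, and proceed as follows.

**Naming the pieces.** Let $B$ range over the neighbourhoods of the components of $G-Z$, and let $P_B$ be the union of the components with neighbourhood $B$. Each numbering $\pi$ of $B$ makes $P_B$ into a piece $(P_B,\pi)$.

For every such $\pi$ and every component $C$ of $P_B$, give each vertex of $C$ the set of numbers of its neighbours in $B$ as an additional colour. Then label and encode $C$ by Lemma 4.1. Define the *code* of $(P_B,\pi)$ as the sorted list of the encodings of its components. Two of our pieces have the same code if and only if they are isomorphic. Listing the labelled components in sorted order gives a labelling of $P_B$, and the labelled piece is determined by its code.

Call $\pi$ *best* if its code is lexicographically least among those for $B$. The best numberings form a coset of the group of the piece, so they also tell us what this group is. The *name* of $B$ is the rank of its least code among the least codes of all the sets $B$. We keep a table that translates names into codes.

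**Reducing the graph.** For each $B$ choose a best numbering $\pi$. Replace $P_B$ by the representative $R_B$ with the same type and group as $(P_B,\pi)$, attached to $B$ according to $\pi$. Colour each new vertex by the pair consisting of the name of $B$ and its colour in $R_B$. The vertices of $Z$ keep their colours, which we regard as distinct from the new ones. Finally replace all colours by their ranks, and record this in the table. Call the resulting graph $G'$.

Performing the replacements one at a time, we see that $G'$ has tree-width at most $w$. By Theorem B,

$$|G'|\le\varepsilon n+s(\varepsilon n+1)=n/4+s\le n/2.$$

The isomorphism type of $G'$ does not depend on which best numberings were chosen. Indeed, two best numberings of $B$ give isomorphic pieces, and hence the same representative. They differ by an element of the group, and this element extends to an automorphism of $R_B$. Since $Z$ is canonical, we conclude that

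$$\text{the isomorphism type of }G'\text{ and the table depend only on the isomorphism type of }G.\tag{7}$$

**Lifting the labelling.** Label $G'$ canonically by recursion. We turn this into a labelling of $G$ in which the vertices of $Z$ come first, in the order of their labels in $G'$.

For each $B$, let $\pi_B$ be the best numbering that lists $B$ with the lexicographically least sequence of labels. Order the sets $B$ by these sequences. After $Z$, list the graphs $P_B$ in this order, each labelled as it was for the code of $(P_B,\pi_B)$.

We claim that the labelled graph so obtained is determined by the labelled graph $G'$ and the table. The colours of $G'$ identify $Z$ and the original colours on it. The sets $B$ are the neighbourhoods of the components of $G'-Z$, and the copy of $R_B$ is the union of the components with neighbourhood $B$. Its colours give the name of $B$. The name gives the least code, which in turn gives the representative.

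Since $R_B$ has the same group as the piece it replaced, the best numberings of $B$ are precisely those for which this copy is isomorphic to the representative. So $\pi_B$ is determined too. The code then determines the labelled graph $P_B$ and its edges to $B$. This proves the claim, and by (7) and induction our labelling of $G$ is canonical.

**Running time.** Each $B$ has at most $\ell!$ numberings. All the encodings together therefore have length $O(n)$, and their symbols are integers of size $O(n)$. Such strings can be sorted lexicographically in time $O(n)$ [1]. We sort the encodings of the components first, and then the lists of their ranks. Grouping the components by neighbourhood, ranking the colours and ordering the sets $B$ are done by radix sorts.

The pieces, with their terminals, are subgraphs of $G$ of total order $O(n)$. So their types can be computed in time $O(n)$ as well. Apart from the recursive call, the algorithm thus takes linear time. As $|G'|\le n/2$, its total running time is $O(n)$. ∎

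Our proof gives no explicit bound on the constant in Theorem A. The numbers in Theorem 2.2 come from a compactness argument, and the representatives are merely shown to exist. It would be interesting to have a computable bound, and to know how fast it must grow with $w$.

Can graphs be labelled canonically in linear time in *every* proper minor-closed class? Theorem A settles this for the classes that omit a planar graph, and Hopcroft and Wong [17] gave a linear-time isomorphism test for planar graphs. In general the adhesion in Theorem B can no longer be bounded independently of $\varepsilon$, as large grids show, so a further kind of reduction would be needed.
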